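\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\sign}{\mathrm{sign}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\KTW}{\mathrm{KTW}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{On the Difference Between Approximation Resistance\\ and Strong Approximation Resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a nearly satisfiable instance of $\CSP(P)$, one can try to satisfy noticeably more constraints than a random assignment does. An easier task is to satisfy either noticeably more or noticeably fewer. The predicate $P$ is approximation resistant if the first task is intractable, and strongly approximation resistant if the second is too. Khot, Tulsiani, and Worah characterized the strong notion, under the Unique Games Conjecture, by the existence of a vanishing measure. Whether the two notions agree has remained open.

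We show that they do not. For every $\gamma>0$ we give a predicate accepting at least a $1/2-\gamma$ fraction of its inputs such that, on satisfiable instances, beating a random assignment is NP-hard while violating every constraint takes linear time. We also separate the notions for even predicates and, under the Unique Games Conjecture, for a symmetric predicate of arity $10$. In our family of even predicates, resistance is decided by whether a prescribed polynomial is nonpositive on $[-1,1]$. To analyze this family we use sums over matchings of pairwise biases, following the approach of Huang and Potechin to presidential type predicates.
\end{abstract}

\section{Introduction}
An instance of a constraint satisfaction problem (CSP) is a list of local conditions on a set of variables, and the goal is to meet as many of them as we can. The simplest algorithm ignores the instance and picks a random assignment. A basic question is to decide for which types of constraints an efficient algorithm can improve on this, when it is promised that almost all constraints can be met.

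Both answers occur. H{\aa}stad \cite{Has01} proved that no improvement is possible for 3-XOR or 3-SAT unless $\mathrm{P}=\mathrm{NP}$, and such predicates are called approximation resistant. For predicates on two variables, the semidefinite programming method of Goemans and Williamson \cite{GW95} gives an improvement.

For 3-XOR more is true: it is also hard to find an assignment which is noticeably \emph{worse} than a random one. Khot, Tulsiani, and Worah \cite{KTW14} called this strong approximation resistance and characterized it, assuming the Unique Games Conjecture (UGC) \cite{Khot02}. Their theorem would characterize approximation resistance itself if the two notions were the same, and to our knowledge no predicate has been shown to tell them apart. In this paper we construct such predicates.

\subsection{Definitions}
We begin with the terms needed to state the results.

\begin{definition}
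A \emph{predicate} of arity $k$ is a function $P:\{-1,1\}^k\to\{0,1\}$ which is not identically zero. Its \emph{density} is $r_P=\E_x[P(x)]$, where $x$ is uniform. We call $P$ \emph{even} if $P(-x)=P(x)$, \emph{odd} if $P(-x)=1-P(x)$, and \emph{symmetric} if $P(x)$ depends only on $\sum_i x_i$.
\end{definition}

\begin{definition}
An instance $\Phi$ of $\CSP(P)$ is a list of constraints $P(s_1x_{i_1},\ldots,s_kx_{i_k})$ with nonnegative rational weights of total $1$. In each constraint the indices $i_1,\ldots,i_k$ are distinct and $s_1,\ldots,s_k\in\{-1,1\}$. We write $\val(x)$ for the weight of the constraints which $x$ satisfies, and $\OPT(\Phi)=\max_x\val(x)$.
\end{definition}

\begin{definition}
A predicate $P$ is \emph{approximable} if for some $\epsilon>0$ there is a randomized polynomial time algorithm which, whenever $\OPT(\Phi)\ge1-\epsilon$, finds with probability at least $2/3$ an assignment with $\val(x)\ge r_P+\epsilon$. It is \emph{weakly approximable} if this holds with the goal relaxed to $|\val(x)-r_P|\ge\epsilon$.

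A predicate is \emph{approximation resistant} if it is not approximable, and \emph{strongly approximation resistant} if it is not weakly approximable.
\end{definition}

\begin{definition}
We say that $P$ is \emph{NP-hard to approximate on satisfiable instances} if for every $\epsilon>0$ it is NP-hard to distinguish $\OPT(\Phi)=1$ from $\OPT(\Phi)\le r_P+\epsilon$. We say that $P$ is \emph{UG-hard to approximate} if, assuming the UGC, for every $\epsilon>0$ it is NP-hard to distinguish $\OPT(\Phi)\ge1-\epsilon$ from $\OPT(\Phi)\le r_P+\epsilon$.
\end{definition}

\begin{remark}
A predicate which is NP-hard to approximate on satisfiable instances is approximation resistant unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For odd predicates the two notions of resistance agree, since $\val(-x)=1-\val(x)$.
\end{remark}

The criterion of \cite{KTW14} asks for a \emph{vanishing measure}, that is, a measure satisfying one linear condition at each Fourier level. We recall it in Definition~\ref{def:vanish}.

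\subsection{Our Results}
Our first theorem separates the two notions by a wide margin.

\begin{theorem}\label{thm:literal}
For every $\gamma>0$ there is a predicate $P$ with $r_P\ge1/2-\gamma$ such that:
\begin{enumerate}
\item $P$ is NP-hard to approximate on satisfiable instances.
\item There is a deterministic linear time algorithm which, for every $\epsilon\ge0$, finds an assignment with $\val(x)\le\epsilon$ whenever $\OPT(\Phi)\ge1-\epsilon$.
\item $P$ has no vanishing measure.
\end{enumerate}
\end{theorem}

\begin{remark}
Every input accepted by this predicate has $x_1=1$. Thus a predicate can dictate the value of one of its inputs and still be approximation resistant.
\end{remark}

The algorithm in Theorem~\ref{thm:literal} relies on negating a good assignment, which has no effect when the predicate is even. Our second theorem handles even predicates. It also shows that the obstruction to a vanishing measure can be postponed to an arbitrarily high level, and that resistance can depend on an arbitrary polynomial inequality in one variable.

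\begin{theorem}\label{thm:even}
Let $h$ be a nonzero even polynomial with rational coefficients whose lowest order term has degree $d\ge4$. There are an even predicate $P$, an integer $t$, and a constant $\xi>0$ such that:
\begin{enumerate}
\item If the inputs are independent, the first $t$ have mean $m$, and the rest have mean $0$, then $\E[P]=r_P+\xi h(m)$.
\item $P$ is weakly approximable and has no vanishing measure, although some probability measure vanishes at every level below $d$.
\item If $h\le0$ on $[-1,1]$, then $P$ is NP-hard to approximate on satisfiable instances.
\item If $h(m)>0$ for some $m\in[-1,1]$, then $P$ is approximable.
\end{enumerate}
\end{theorem}

\begin{remark}
Taking $h=-m^d$ gives a separation for each even $d\ge4$. The polynomials $-m^4$ and $-m^4+2m^6$ have the same lowest order term but fall on opposite sides of the theorem. So in this family the sign of the first level which fails to vanish does not decide resistance.
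\end{remark}

These predicates are built for the purpose. The last theorem shows that the phenomenon also occurs for a very simple predicate.

\begin{theorem}\label{thm:sym}
Let $P$ be the predicate of arity $10$ which accepts when exactly two or exactly six of its inputs are $1$. Then $P$ is weakly approximable, has no vanishing measure, and is UG-hard to approximate.
\end{theorem}

Only Theorem~\ref{thm:sym} involves the UGC, of which a proof has recently been announced \cite{OAI26}.

\subsection{Relationship to Prior Work}
Raghavendra \cite{Rag08} showed that, under the UGC, a standard semidefinite program (SDP) determines the approximability of every CSP. The most widely used explicit condition for hardness is due to Austrin and Mossel \cite{AM09}: it suffices that the accepted inputs support a balanced pairwise independent distribution. Chan \cite{Chan16} obtained NP-hardness when this distribution is uniform on a subgroup. Such a distribution gives a vanishing measure, so these predicates cannot separate the two notions. Neither can the resistant threshold function of Potechin \cite{Pot18}, which is odd. Austrin and Khot \cite{AK13} characterized resistance for even predicates on $k$-partite instances. The instances in our hardness proofs are not $k$-partite.

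The general theorem is the following.

\begin{theorem}[Khot, Tulsiani, and Worah \cite{KTW14}]
If $P$ has no vanishing measure, then it is weakly approximable. If $P$ has a vanishing measure then, assuming the UGC, it is NP-hard to approximate even weakly.
\end{theorem}

An arXiv version of that work \cite{KTW13} states more, namely that a predicate with no vanishing measure is approximable, so that the two notions coincide. The published version claims only the theorem above, and later papers \cite{GT16,Pot18,HP19} keep the notions apart. Theorem~\ref{thm:literal} shows that the stronger statement is false unless $\mathrm{NP}\subseteq\mathrm{BPP}$. It is consistent with the published theorem.

Our work draws on three earlier ideas.
\begin{enumerate}
\item Huang and Potechin \cite{HP19}, building on \cite{Pot18}, specify a rounding scheme by making its moments sums over matchings of pairwise biases. They evaluate these sums at the hardest points of the KTW polytope, and they pay for the error at other points with the slack in a low degree inequality. This is how we analyze the predicates of Theorem~\ref{thm:even}. They point out that the method produces combinations of schemes with possibly negative coefficients, which is harmless for their odd predicates. We show that in general negative coefficients cannot be removed.

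\item Hast \cite{Hast05}, and then Austrin and H{\aa}stad \cite[Section 8]{AH13}, proved resistance of some predicates by correlating two inputs in such a way that their degree two term can only lower the value. These are the closest earlier results. An example from \cite{AH13} is singled out in \cite{KTW13} as a resistant predicate for which no vanishing measure was in hand. Our hardness arguments extend this one-sided reasoning to all degrees. The main new step is to exclude \emph{every} vanishing measure.

\item Guruswami and Lee \cite{GL17} proved that the Austrin--Mossel condition is necessary for a symmetric predicate when the set of accepted weights is an interval or the predicate is even. They left the general case open without a conjecture. Theorem~\ref{thm:sym} shows that the condition is not necessary in general. Its proof uses a positively correlated distribution, as is done for CSPs without negations in \cite{AH13,GL17}, together with a signed form of Hast's linear criterion \cite{Hast05}.
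\end{enumerate}

\section{Techniques for Analyzing Boolean Predicates}
This section collects the tools that we use for all three theorems.

\subsection{Fourier Analysis}
A function $a:\{-1,1\}^t\to\mathbb{R}$ has the expansion $a(y)=\sum_{I\subseteq[t]}\hat a_Iy_I$, where $y_I=\prod_{i\in I}y_i$. The \emph{weight} of $y$ is its number of coordinates equal to $1$, and $\one$ is the point of weight $t$.

\begin{definition}
The \emph{profile} of $a$ is the polynomial $A(m)=\E[a(y)]$, where the coordinates of $y$ are independent with mean $m$.
\end{definition}

Let $\beta_j$ be the average of $a$ over the points of weight $j$. We have two formulas for the profile:
\begin{equation}\label{eq:profile}
A(m)=\sum_{I\subseteq[t]}\hat a_Im^{|I|}=\sum_{j=0}^t\beta_jB_j(m),
\qquad B_j(m)=\binom tj\Big(\frac{1+m}2\Big)^j\Big(\frac{1-m}2\Big)^{t-j}.
\end{equation}

\subsection{The Standard SDP for CSPs}
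The standard SDP has a unit vector $v_0$, a unit vector for each variable, and a \emph{local distribution} on $\{-1,1\}^k$ for each constraint. The vector of a negated variable is the negated vector.

When we discuss one constraint, $x_1,\ldots,x_k$ denote its literals and $v_1,\ldots,v_k$ their vectors. The local distribution must have biases $b_i=\E[x_i]=\langle v_0,v_i\rangle$ and pairwise biases $b_{ij}=\E[x_ix_j]=\langle v_i,v_j\rangle$. We write $b$ for the list of these numbers. The \emph{loss} $\epsilon_C$ of a constraint $C$ is the probability that $P=0$ under its local distribution. The SDP minimizes the average loss. If $\OPT(\Phi)\ge1-\epsilon$ with $\epsilon>0$, then a solution with average loss at most $2\epsilon$ can be found in polynomial time.

\begin{definition}
The \emph{KTW polytope} $\KTW_P$ is the set of lists $b$ which come from distributions on $P^{-1}(1)$.
\end{definition}

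We quote two hardness results.

\begin{theorem}[H{\aa}stad \cite{Has01}]\label{thm:hastad}
For every $\epsilon>0$ the following problem is NP-hard. Given a CNF formula with three distinct variables in each clause, decide whether it is satisfiable or every assignment satisfies at most a $7/8+\epsilon$ fraction of its clauses.
\end{theorem}

\begin{theorem}[Raghavendra \cite{Rag08}]\label{thm:rag}
Suppose that for every $\epsilon>0$ there is an instance $\Phi$ of $\CSP(P)$ which has an SDP solution of average loss at most $\epsilon$ and has $\OPT(\Phi)\le r_P+\epsilon$. Then $P$ is UG-hard to approximate.
\end{theorem}

\subsection{Choosing Rounding Schemes}
The \emph{advantage} of a rounding scheme on a constraint is
\[
\Adv=\Pr[P(x)=1]-r_P=\sum_{I\ne\emptyset}\hat P_I\,\E[x_I].
\]
Let $b_I$ denote the biases and pairwise biases whose indices lie in $I$. Call a continuous function $f(b_I)$ \emph{admissible} if it is unchanged when the indices in $I$ are permuted, and changes sign when one literal in $I$ is negated. These are the natural candidates for $\E[x_I]$.

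\begin{definition}\label{def:vanish}
A probability measure $\Lambda$ on $\KTW_P$ \emph{vanishes at level $d$} if
\[
\int\sum_{|I|=d}\hat P_I\,f(b_I)\,d\Lambda(b)=0
\]
for every admissible function $f$ on $d$ indices. It is a \emph{vanishing measure} if it vanishes at all levels $1,\ldots,k$.
\end{definition}

This is the definition of \cite{KTW14}, with their signed measures tested against continuous functions. We mainly use the following admissible functions, which are the even degree analogues of those in \cite{HP19}.

\begin{definition}
Let $M_I(b)$ be the sum, over all perfect matchings of $I$, of the product of the $b_{ij}$ along the matching. Set
\[
L_1(b)=\sum_i\hat P_{\{i\}}b_i,\qquad L_d(b)=\sum_{|I|=d}\hat P_I\,M_I(b)\quad\text{for even }d\ge2 .
\]
\end{definition}

\begin{example}
We have $M_{\{1,2\}}=b_{12}$ and $M_{\{1,2,3,4\}}=b_{12}b_{34}+b_{13}b_{24}+b_{14}b_{23}$. If $|I|$ is odd, then $M_I=0$.
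\end{example}

For $m\in[-1,1]$ and an odd function $\psi:\mathbb{R}\to[-1,1]$, define a scheme $R(m,\psi)$ as follows. It draws a standard Gaussian vector $g$ and then sets the variables independently, giving the variable with vector $v$ the mean $m\,\psi(\langle g,v\rangle)$. Let $\psi_s(u)=\sin(su)$, where $0<s\le1$. Wick's formula says that $\E\prod_{i\in I}\langle g,v_i\rangle=M_I(b)$. Since $|\sin u|\le|u|$ and $|\sin u-u|\le|u|^3/6$, the scheme $R(m,\psi_s)$ has
\begin{equation}\label{eq:wick}
\E[x_I]=m^{|I|}\big(s^{|I|}M_I(b)+O(s^{|I|+2})\big).
\end{equation}
The error term does not depend on $m$, and its hidden constant depends only on $k$.

The next lemma is a special case of the principle in \cite{KTW14,Pot18} that admissible functions can be realized by signed combinations of schemes. Appendix~\ref{app:round} gives a direct proof.

\begin{lemma}\label{lem:weak}
Let $F$ be a linear combination of $L_1,L_2,L_4,L_6,\ldots$ with coefficients of either sign. If $F>0$ on $\KTW_P$, then $P$ is weakly approximable and has no vanishing measure.
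\end{lemma}

\section{Techniques for Separating the Two Notions}

\subsection{High Level Overview}
The predicates of Theorems~\ref{thm:literal} and~\ref{thm:even} have $t$ \emph{control inputs} $y$ and many further inputs $z$. For uniform $z$ they accept with a prescribed probability $a(y)$. We proceed as follows.
\begin{enumerate}
\item In the hard instances, all control positions are filled from one pool of variables. An assignment influences them only through its mean $m$ on the pool. The inputs $z$ encode a 3-SAT formula. If the formula is satisfiable, then setting the pool to $1$ lets us satisfy everything. In the other case the value is essentially at most $A(m)$, where $A$ is the profile of $a$.

\item So for hardness it is enough that $A$ is \emph{maximized} at $m=0$. For the corresponding point of the KTW polytope to give a vanishing measure, $A$ would have to be \emph{constant}. The separation comes from the room between these conditions.

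\item We must also exclude all other measures on the polytope. For Theorem~\ref{thm:literal} we do this by forcing $y_1=1$.

\item For Theorem~\ref{thm:even} we follow \cite{HP19}. We measure the distance from the hardest points by the probability $\Delta$ that the control inputs are not all equal. At $\Delta=0$ the matching sum $L_d$ is a nonzero constant, and in general it differs from this constant by $O(\Delta)$. We design $a$ so that $L_2\ge\lambda\Delta$ for some $\lambda>0$. A large multiple of $L_2$ then absorbs the error throughout the polytope.
\end{enumerate}

\subsection{Predicates with a Prescribed Profile}
\begin{definition}
A \emph{template} is a function $a:\{-1,1\}^t\to[0,1]$ whose values are dyadic rationals and which has $a(\one)=\kappa$, where $\kappa=(7/8)^c$ for some integer $c\ge1$.
\end{definition}

\begin{definition}
Let $a$ be a template and let $w\ge1$. Choose $\ell$ so that every $2^\ell a(y)$ is an integer. The predicate $P_{a,w}(y,z)$ has $t$ inputs $y$, and inputs $z$ which form $3c+\ell$ blocks of size $w$. Let $\sigma_1,\ldots,\sigma_{3c},\tau_1,\ldots,\tau_\ell$ be the products of the inputs in these blocks.
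\begin{itemize}
\item If $a(y)=\kappa$, the predicate accepts when each triple $(\sigma_{3i-2},\sigma_{3i-1},\sigma_{3i})$, $i\in[c]$, contains a $1$.
\item Otherwise, it accepts when $\tau$ is among the first $2^\ell a(y)$ points of $\{-1,1\}^\ell$ in lexicographic order.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:basic}
Let $P=P_{a,w}$ and let $A$ be the profile of $a$.
\begin{enumerate}
\item $\E_z[P(y,z)]=a(y)$. In particular $r_P=A(0)$, and $P(y,z)=1$ implies $a(y)>0$.
\item If $I\subseteq[t]$, then $\hat P_I=\hat a_I$. If $I\not\subseteq[t]$ and $|I|<w$, then $\hat P_I=0$.
\item If $a(-y)=a(y)$ for all $y$ and $w$ is even, then $P$ is even.
\end{enumerate}
\end{prop}
\begin{proof}
For uniform $z$ the block products are uniform and independent. This gives item 1 and the first part of item 2. As $P$ depends on $z$ only through the block products, a set with a nonzero Fourier coefficient contains every block that it meets. Finally, if $w$ is even, then negating $z$ preserves the block products.
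\end{proof}

\begin{lemma}\label{lem:hard}
If the profile of a template $a$ satisfies $A(m)\le A(0)$ for all $m\in[-1,1]$, then $P_{a,w}$ is NP-hard to approximate on satisfiable instances, for every $w\ge1$.
\end{lemma}
\begin{proof}
Fix $\epsilon\in(0,1/8)$ and take a formula from Theorem~\ref{thm:hastad}. Make $c$ copies of it on disjoint sets of variables. Replace every variable by a block of $w$ new variables, whose product stands for its value, with $1$ meaning true. A negated occurrence is represented by negating the first variable of the block. Add $\ell$ further blocks of new variables and a pool of $n=\lceil t^2/\epsilon\rceil$ new variables.

The weight of a constraint is its probability under the following independent choices.
\begin{enumerate}
\item Fill $y$ with a uniformly random tuple of $t$ distinct pool variables, none negated.
\item For each $i\in[c]$, choose a random clause from the $i$th copy. Use its three blocks for $\sigma_{3i-2},\sigma_{3i-1},\sigma_{3i}$.
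\item Use the $\ell$ further blocks for $\tau$, negating the first variable of each with probability $1/2$.
\end{enumerate}
The variables in each constraint are distinct, and the instance has polynomial size.

If the formula is satisfiable, set the pool to $1$ and make the block products agree with a satisfying assignment in every copy. Then $y=\one$ in every constraint and all chosen clauses are true, so the value is $1$.

Suppose instead that at most a $7/8+\epsilon$ fraction of the clauses can be satisfied. Fix any assignment and condition on $y$. The vector $\tau$ is uniform, and the $c$ chosen clauses are all true with probability at most $(7/8+\epsilon)^c\le\kappa+c\epsilon$. Thus the constraint holds with probability at most $a(y)+c\epsilon$. Let $m$ be the mean of the assignment on the pool. The distribution of $y$ is within total variation distance $t^2/n\le\epsilon$ of independent bits with mean $m$. The value is therefore at most
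\[
A(m)+(c+1)\epsilon\le A(0)+(c+1)\epsilon .
\]
Since $A(0)$ is the density and $\epsilon$ can be arbitrarily small, the lemma follows.
\end{proof}

\begin{example}
Let $t=3$ and $\kappa=(7/8)^{13}<1/5$. Put $a(y)=0$ if $y_1=-1$, put $a(1,-1,-1)=5\kappa$, and put $a(y)=\kappa$ at the other three points. Then
\[
A(m)=\kappa\cdot\frac{1+m}{2}\cdot(2-2m+m^2)=\kappa-\frac{\kappa}{2}\,m^2(1-m)\le A(0).
\]
So $P_{a,1}$ is NP-hard to approximate, even though it forces $y_1=1$.
\end{example}

\section{Proof of Theorem~\ref{thm:literal}}
We first raise the density in the last example to nearly $1/2$, and then give the algorithm.

\subsection{Choosing the Template}
\begin{lemma}\label{lem:half}
For every sufficiently large odd $t$ there is a template $a$ which is zero whenever $y_1=-1$, has $A(0)\ge1/2-1/\sqrt t$, and has $A(m)\le A(0)$ for all $m\in[-1,1]$.
\end{lemma}
\begin{proof}
Let $\kappa=(7/8)^{11}<1/4$, $S(y)=\sum_iy_i$, and $U=\{y:y_1=1\}$. By \eqref{eq:profile},
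\[
T:=\sum_ya(y)S(y)=2^tA'(0).
\]
We construct $a$ so that $T=0$. Start with $a(\one)=\kappa$, with $a=1$ on the rest of $U$, and with $a=0$ outside $U$. At this stage $T=2^{t-1}-(1-\kappa)t>0$.

Go through $U\setminus\{\one\}$ in order of decreasing $S$, resetting $a(y)$ to $0$. Stop at the first point whose resetting would make $T$ negative, and let $\theta$ be the value of $S$ there. By the central limit theorem, the sum of $S(y)$ over the points of $U$ with $S(y)>\sqrt t$ is $\Omega(2^t\sqrt t)$. So for large $t$ the process does stop, and $\sqrt t<\theta\le t-2$. At most $2^{t-1}/\sqrt t$ points have been reset, and $T$ is now a dyadic rational in $[0,t)$.

Finally, lower $a$ by dyadic amounts on at most $t$ points of $U$ with $S(y)=1$, so that $T=0$. The result is a template. Its mean $r=A(0)$ satisfies
\[
\frac12-\frac1{2\sqrt t}-\frac{t+1}{2^t}\le r<\frac12 .
\]
For large $t$ this gives $r\ge1/2-1/\sqrt t>\kappa$.

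It remains to bound the profile. A $j/t$ fraction of the points of weight $j$ lie in $U$. The averages $\beta_j$ therefore behave as follows.
\begin{itemize}
\item If $2j-t<0$, then $\beta_j=j/t$. These values increase from $\beta_0=0<r$.
\item If $0<2j-t<\theta$, then $\beta_j\ge1/2>r$. Indeed $\beta_j=j/t$, except that at $j=(t+1)/2$ it may be lower by up to $t/\binom tj$, which is less than $1/(2t)$ for large $t$.
\item If $2j-t>\theta$, then $\beta_j\le\kappa<r$.
\end{itemize}
Whatever happens at $2j-t=\theta$, the sequence $\beta_j-r$ has at most two sign changes. For $|m|<1$ put $u=(1+m)/(1-m)$. By \eqref{eq:profile},
\[
A(m)-r=\Big(\frac{1-m}2\Big)^t\sum_{j=0}^t(\beta_j-r)\binom tj u^j .
\]
By Descartes' rule of signs, the sum has at most two positive roots, counted with multiplicity. Since $A(0)=r$ and $A'(0)=0$, both are at $u=1$. So the sum does not change sign for $u>0$. It is negative at $u=0$, and hence $A(m)\le r$ on $[-1,1]$.
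\end{proof}

\subsection{Violating the Constraints}
\begin{proof}[Proof of Theorem~\ref{thm:literal}]
Take $a$ from Lemma~\ref{lem:half} with $1/\sqrt t\le\gamma$, and let $P=P_{a,1}$. Proposition~\ref{prop:basic} gives the bound on $r_P$, and Lemma~\ref{lem:hard} gives item 1.

For item 2, note that a constraint is violated whenever its first literal is false. For each variable, consider the constraints in which it comes first, and give it the value which makes the larger weight of these first literals false. This maximizes the total weight of constraints with a false first literal. If $\OPT(\Phi)\ge1-\epsilon$, the negation of an optimal assignment shows that this maximum is at least $1-\epsilon$. Our assignment thus has value at most $\epsilon$.

For item 3, use the admissible functions $f(b_I)=\prod_{i\in I}(-b_i)$. Every $b\in\KTW_P$ has $b_1=1$. So $P$ never accepts independent inputs with means $-b_1,\ldots,-b_k$, which means that
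\[
\sum_{I\ne\emptyset}\hat P_I\,f(b_I)=-r_P<0\qquad\text{for all }b\in\KTW_P .
\]
A vanishing measure would make the integral of the left side zero.
\end{proof}

\section{Proof of Theorem~\ref{thm:even}}
This section has three parts. We choose a template with the required profile, prove that $L_2$ has slack away from the hardest points, and use this slack in two algorithms.

\subsection{Choosing the Template}
Fix an even integer $t\ge\max(64,\deg h)$, and write $h(m)=\sum_ih_im^i$. For $0\le j\le t$, let $y^{(j)}$ be the point whose first $j$ coordinates are $1$ and whose other coordinates are $-1$. The symmetric function
\[
\sum_ih_i\binom ti^{-1}\sum_{|I|=i}y_I
\]
has profile $h$. Let $\tilde h_j$ be its value at weight $j$. Then $\sum_j\tilde h_jB_j(m)=h(m)$, and $\tilde h_j=\tilde h_{t-j}$ because $h$ is even. Multiplying $h$ by a positive integer does not affect the theorem, so we may assume that every $\tilde h_j$ is an integer.

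For a large integer $N$, put
\[
H_j=1+2^{-N}(\tilde h_j-\tilde h_0).
\]
Then $H_0=H_t=1$, and every $H_j$ tends to $1$ as $N$ grows. With $\kappa=(7/8)^c$, define
\[
a(\pm\one)=\kappa,\qquad a(\pm y^{(j)})=\frac\kappa2\binom tjH_j\quad\text{for }0<j<t,
\]
and let $a$ be zero elsewhere. We take $N$ large enough that all $H_j$ are positive and Lemma~\ref{lem:slack} below holds. We then take $c$ large enough that $a\le1$. Thus $a$ is a template with $a(-y)=a(y)$.

For $0<j<t$, the points of weight $j$ in the support of $a$ are $y^{(j)}$ and $-y^{(t-j)}$. Hence $\beta_j=\kappa H_j$ for all $j$, and \eqref{eq:profile} gives
\begin{equation}\label{eq:Ah}
A(m)=A(0)+\xi h(m),\qquad\xi=\kappa2^{-N}.
\end{equation}

Let $P=P_{a,w}$, where $w>t$ is even. If $h$ is positive somewhere on $[-1,1]$, we ask for a little more. In that case fix $m_0\in(0,1)$ with $h(m_0)>0$, put $\gamma_0=\xi h(m_0)$, and take $w$ so large that
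\begin{equation}\label{eq:w}
(3c+\ell)\,m_0^w\le\gamma_0/2 .
\end{equation}
By Proposition~\ref{prop:basic}, $P$ is even, and up to level $t$ its Fourier coefficients are those of $a$. Item 1 of the theorem is \eqref{eq:Ah}. Item 3 follows from \eqref{eq:Ah} and Lemma~\ref{lem:hard}.

\subsection{Slack at Degree Two}
We need an inequality for the binomial distribution, which is proved in Appendix~\ref{app:binom}.

\begin{prop}\label{prop:binom}
Let $t\ge64$, and let $J$ be binomial with parameters $t$ and $1/2$. For every integer $l$ with $0<l<t$, we have $\E\big[(t-2|J-l|)^2\big]>t$.
\end{prop}

For a local distribution, write $\Delta=\Pr[y\notin\{\one,-\one\}]$. Clearly
\begin{equation}\label{eq:close}
b_{ij}\ge1-2\Delta\qquad\text{for all }i<j\le t .
\end{equation}

\begin{lemma}\label{lem:slack}
If $N$ is sufficiently large, then there are constants $\lambda,K_0>0$ such that every local distribution satisfies
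\[
L_2(b)\ge\lambda\Delta-K_0\,\epsilon_C .
\]
\end{lemma}
\begin{proof}
Let $a_2(y)=\sum_{i<j}\hat a_{\{i,j\}}y_iy_j$. Then $L_2(b)$ is the expectation of $a_2(y)$ under the local distribution. By \eqref{eq:profile}, $a_2(\pm\one)$ is the coefficient of $m^2$ in $A$, which is zero because $d\ge4$.

Expanding the Fourier coefficients of $a$, we get
\[
a_2(y)=2^{-t}\sum_{y'}a(y')\,\frac{\langle y,y'\rangle^2-t}{2}.
\]
Since $\langle y^{(j)},y^{(l)}\rangle=t-2|j-l|$, this gives
\[
a_2(\pm y^{(l)})=\frac\kappa2\,\E\Big[H_J\big((t-2|J-l|)^2-t\big)\Big].
\]
The $H_j$ tend to $1$. So by Proposition~\ref{prop:binom}, for large $N$ this is positive for all $0<l<t$, regardless of $\kappa$. Let $\lambda$ be the least of these values, and let $K_0=\lambda+\max_y|a_2(y)|$.

If $P(y,z)=1$, then $y$ is in the support of $a$. Hence for all $y$ and $z$,
\[
a_2(y)\ge\lambda\cdot1_{\{y\ne\pm\one\}}-K_0\cdot1_{\{P(y,z)=0\}} .
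\]
Taking expectations proves the lemma.
\end{proof}

\subsection{Evaluating the Rounding Schemes}
\begin{proof}[Proof of item 2 of Theorem~\ref{thm:even}]
Let $A_d=\sum_{|I|=d}\hat a_I$. By \eqref{eq:profile} and \eqref{eq:Ah}, $A_d=\xi h_d\ne0$. A set of size $d$ has $(d-1)!!$ perfect matchings. If the set lies in $[t]$, then by \eqref{eq:close} the product along each matching differs from $1$ by at most $d\Delta$. Since $d\le t<w$, only subsets of $[t]$ contribute to $L_d$. Therefore
\[
\left|\frac{L_d(b)}{(d-1)!!}-A_d\right|\le K\Delta,\qquad\text{where }K=d\sum_{|I|=d}|\hat a_I| .
\]
Now define
\[
F=\frac K\lambda\,L_2+\frac{\sign(A_d)}{(d-1)!!}\,L_d .
\]
Every point of $\KTW_P$ comes from a local distribution with zero loss. By Lemma~\ref{lem:slack}, on the whole polytope
\[
F(b)\ge K\Delta+|A_d|-K\Delta=|A_d|>0 .
\]
Lemma~\ref{lem:weak} shows that $P$ is weakly approximable and has no vanishing measure.

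For the last assertion, let $y$ be uniform on $\{\one,-\one\}$, and fix $z$ to be the all-ones vector. These inputs are accepted, so they define a point $b^*\in\KTW_P$. It has $b^*_i=0$ and $b^*_{ij}=1$ for all indices in $[t]$. Let $1\le j<d$ and let $f$ be admissible on $j$ indices. Only subsets of $[t]$ contribute at level $j$, and $f(b^*_I)$ is the same for all of them. So $\sum_{|I|=j}\hat P_If(b^*_I)$ is a multiple of $\sum_{|I|=j}\hat a_I=\xi h_j=0$. The point mass at $b^*$ thus vanishes at every level below $d$.
\end{proof}

When $h\le0$, the coefficient of $L_d$ in $F$ is negative. Item 3 shows that no algorithm can then turn $F$ into a positive advantage, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. When $h$ takes a positive value, we can replace $L_d$ by an actual rounding scheme.

\begin{proof}[Proof of item 4 of Theorem~\ref{thm:even}]
We mix two schemes. The first is $R(1,\psi_s)$, for a small constant $s$. As $P$ is even, \eqref{eq:wick} and Lemma~\ref{lem:slack} show that its advantage on a constraint satisfies
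\[
\Adv_1\ge s^2L_2(b)-K_1s^4\ge s^2\lambda\Delta-s^2K_0\epsilon_C-K_1s^4,
\]
where $K_1$ depends only on $P$.

The second is $R(m_0,\sign)$. Given $g$, the block products are independent of each other and of $y$, and each has bias at most $m_0^w$ in absolute value. By \eqref{eq:w}, replacing them with uniform bits changes the acceptance probability by at most $\gamma_0/2$. After this replacement, if $\langle g,v_1\rangle,\ldots,\langle g,v_t\rangle$ all have the same sign, the acceptance probability is $A(\pm m_0)=r_P+\gamma_0$. By \eqref{eq:close}, a given pair of these signs differs with probability at most
\[
\frac{\arccos(1-2\Delta)}{\pi}=\frac2\pi\arcsin\sqrt\Delta\le\sqrt\Delta .
\]
A union bound and the inequality of arithmetic and geometric means now give
\[
\Adv_2\ge\frac{\gamma_0}2-t\sqrt\Delta\ge\frac{\gamma_0}4-\frac{t^2}{\gamma_0}\,\Delta .
\]

Put $\eta=s^2\lambda\gamma_0/t^2$. Run the first scheme with probability $1/(1+\eta)$ and the second otherwise. The terms in $\Delta$ cancel, and we obtain
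\[
\Adv_1+\eta\,\Adv_2\ge s^2\left(\frac{\lambda\gamma_0^2}{4t^2}-K_1s^2-K_0\epsilon_C\right).
\]
Fix $s$ so that $K_1s^2\le\lambda\gamma_0^2/(8t^2)$. If the average loss is at most $\lambda\gamma_0^2/(16t^2K_0)$, then the expected value of the output exceeds $r_P$ by a positive constant. Keeping the best of a constant number of runs shows that $P$ is approximable.
\end{proof}

\section{A Symmetric Example}
The following predicate needs no auxiliary inputs, and both halves of the argument are short calculations.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Let $S=\sum_{i=1}^{10}x_i$. The predicate accepts the $210$ inputs with $S=2$ and the $45$ inputs with $S=-6$, so $r_P=255/2^{10}$. By symmetry,
\[
\hat P_{\{i\}}=\frac{\E[P\cdot S]}{10}=\frac{15}{2^{10}},\qquad
\hat P_{\{i,j\}}=\frac{\E[P\cdot(S^2-10)]}{90}=-\frac1{2^{10}} .
\]
Every accepted input satisfies $(S-2)(S+6)=0$, which is equivalent to $2S+\sum_{i<j}x_ix_j=1$. Hence on $\KTW_P$ we have
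\begin{equation}\label{eq:sym}
2^{10}\Big(\frac2{15}L_1(b)-L_2(b)\Big)=2\sum_ib_i+\sum_{i<j}b_{ij}=1 .
\end{equation}
By Lemma~\ref{lem:weak}, $P$ is weakly approximable and has no vanishing measure.

For hardness, consider the following instance on $n$ variables. Choose a uniformly random tuple of $10$ distinct variables, and negate all of them with probability $1/2$.

Take a uniformly random input with $S=2$ with probability $3/4$, and a uniformly random input with $S=-6$ otherwise. This distribution on accepted inputs has all biases equal to $0$. By \eqref{eq:sym} and symmetry, all its pairwise biases equal $1/45$. There are $n$ unit vectors orthogonal to $v_0$ whose pairwise inner products are $1/45$. Negating all ten literals changes none of these biases or pairwise biases. So the instance has an SDP solution with zero loss.

An assignment with mean $m$ has value at most $\frac12(A(m)+A(-m))+100/n$, where
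\[
A(m)=2^{-10}\big(210(1+m)^6(1-m)^4+45(1+m)^2(1-m)^8\big)
\]
is the profile of $P$. Writing $u=m^2$, we compute
\begin{align*}
2^{10}\cdot\frac{A(m)+A(-m)}2
&=210(1-u)^4(1+u)+45(1-u)^2(1+15u+15u^2+u^3)\\
&=(1-u)^2(1+u)(255+210u+255u^2)\\
&\le255(1-u^2)(1-u^3)\le255 .
\end{align*}
Thus $\OPT\le r_P+100/n$, and Theorem~\ref{thm:rag} applies.
\end{proof}

\begin{remark}
By \eqref{eq:sym}, the origin is not in $\KTW_P$. So this symmetric predicate supports no balanced pairwise independent distribution. Hast's criterion does not make it approximable, because that criterion needs a nonnegative coefficient on $L_2$.
\end{remark}

\section{Conclusions}
We have shown that approximation resistance is strictly weaker than strong approximation resistance, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The difference persists for even predicates and, under the UGC, for symmetric predicates. A vanishing measure asks for equalities, whereas resistance can follow from an inequality.

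We have not characterized approximation resistance, and several questions remain.
\begin{enumerate}
\item What is the smallest arity at which the two notions differ? Under the UGC, Theorem~\ref{thm:sym} shows that it is at most $10$.
\item Do the notions agree for monotone predicates, or for all linear threshold functions? They agree for threshold functions which are odd.
\item Which symmetric predicates are approximation resistant? By Theorem~\ref{thm:sym}, the answer involves more than pairwise independence.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AH13} P. Austrin and J. H{\aa}stad. On the usefulness of predicates. \emph{ACM Transactions on Computation Theory}, 5(1), 2013. arXiv:1204.5662.
\bibitem{AK13} P. Austrin and S. Khot. A characterization of approximation resistance for even $k$-partite CSPs. In \emph{ITCS}, 2013. arXiv:1301.2731.
\bibitem{AM09} P. Austrin and E. Mossel. Approximation resistant predicates from pairwise independence. \emph{Computational Complexity}, 18(2), 2009.
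\bibitem{Chan16} S. O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{Journal of the ACM}, 63(3), 2016.
\bibitem{GT16} M. Ghosh and M. Tulsiani. From weak to strong LP gaps for all CSPs. arXiv:1608.00497, 2016.
\bibitem{GW95} M. X. Goemans and D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{Journal of the ACM}, 42(6), 1995.
\bibitem{GL17} V. Guruswami and E. Lee. Towards a characterization of approximation resistance for symmetric CSPs. \emph{Theory of Computing}, 13(3), 2017.
\bibitem{Hast05} G. Hast. \emph{Beating a Random Assignment: Approximating Constraint Satisfaction Problems}. PhD thesis, KTH, 2005.
\bibitem{Has01} J. H{\aa}stad. Some optimal inapproximability results. \emph{Journal of the ACM}, 48(4), 2001.
\bibitem{HP19} N. Huang and A. Potechin. On the approximability of presidential type predicates. arXiv:1907.04451, 2019.
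\bibitem{Khot02} S. Khot. On the power of unique 2-prover 1-round games. In \emph{STOC}, 2002.
\bibitem{KTW13} S. Khot, M. Tulsiani, and P. Worah. A characterization of approximation resistance. arXiv:1305.5500, 2013.
\bibitem{KTW14} S. Khot, M. Tulsiani, and P. Worah. A characterization of strong approximation resistance. In \emph{STOC}, 2014.
\bibitem{OAI26} OpenAI. The Unique Games Theorem. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem{Pot18} A. Potechin. On the approximation resistance of balanced linear threshold functions. arXiv:1807.04421, 2018.
\bibitem{Rag08} P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? In \emph{STOC}, 2008.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:weak}}\label{app:round}
\begin{proof}
The functions $b_i$ and $M_I$ are admissible. A vanishing measure would therefore give $F$ integral zero, which is impossible.

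We turn to the algorithm. Let $\gamma>0$ be the minimum of $F$ on the compact set $\KTW_P$. Consider a constraint with loss $\epsilon_C$. Its list $b$ is within distance $2\epsilon_C$ of $\KTW_P$ in the maximum norm. For $\epsilon_C<1$ this follows by conditioning the local distribution on $P=1$, and for $\epsilon_C=1$ it is trivial. As $F$ is a polynomial, $F(b)\ge\gamma-K\epsilon_C$ for a constant $K$. So if $\OPT(\Phi)$ is close enough to $1$, the average of $F(b)$ over the constraints is at least $\gamma/2$.

For fixed $s$, the advantage of $R(m,\psi_s)$ is a polynomial in $m$ of degree at most $k$. By Lagrange interpolation, each of its coefficients is a fixed linear combination of the advantages at $m=0,1/k,\ldots,1$. By \eqref{eq:wick}, for even $d$ the coefficient of $m^d$ is $s^d(L_d(b)+O(s^2))$. Similarly, consider the scheme which sets the variables independently with means $m\langle v_0,v\rangle$. The coefficient of $m$ in its advantage is $L_1(b)$.

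Taking $s$ small, we obtain finitely many schemes $R_q$ and real numbers $c_q$, depending only on $P$ and $F$, such that on every constraint
\[
\Big|\sum_qc_q\,\Adv(R_q)-F(b)\Big|\le\frac\gamma4 .
\]
Now average over the constraints. For some $q$, the expected value of the output of $R_q$ differs from $r_P$ by at least $\gamma'=\gamma/(4\sum_q|c_q|)$. Since $|\val(x)-r_P|\le1$, one run of this scheme has $|\val(x)-r_P|\ge\gamma'/2$ with probability at least $\gamma'/2$. The algorithm runs each scheme $O(1/\gamma')$ times and returns the assignment whose value is farthest from $r_P$.
\end{proof}

\section{Proof of Proposition~\ref{prop:binom}}\label{app:binom}
\begin{proof}
By symmetry we may assume that $1\le l\le t/2$. Write $u_+=\max(u,0)$. We have
\[
4\,\E[(J-l)^2]=t+(t-2l)^2,\qquad\E|J-l|=\frac t2-l+2\,\E[(l-J)_+].
\]
Expanding the square and substituting these gives
\[
\E\big[(t-2|J-l|)^2\big]-t=4l^2-8t\,\E[(l-J)_+].
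\]
There are two cases.
\begin{itemize}
\item Suppose $l\le t/4$. By Hoeffding's inequality, $\E[(l-J)_+]\le l\Pr[J\le t/4]\le le^{-t/8}$. For $t\ge64$ we have $2te^{-t/8}<1$, so $8t\,\E[(l-J)_+]<4l\le4l^2$.
\item Suppose $t/4<l\le t/2$. Then $\E[(l-J)_+]\le\frac12\E|J-t/2|\le\sqrt t/4$. For $t\ge64$ this gives $8t\,\E[(l-J)_+]\le2t^{3/2}\le t^2/4<4l^2$. \qedhere
\end{itemize}
\end{proof}

\end{document}
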